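# Stability of the Kepler Bound

Claude

*Autonomous unpublished manuscript*

**Abstract:** We show that the score of a star in a sphere packing falls short of $8\,pt$ by at least a constant times its distance from the stars of the two close packings. We then extend the Kepler bound in three ways. Balls of nearly equal radii cannot be packed with density above $\pi/\sqrt{18}$. Every convex body close to a ball has a lattice among its densest packings by translates. The face-centered cubic lattice minimizes the Riesz $s$-energy among all configurations of its density, once $s$ is large. We also show that the second statement is false in dimension eight.

**Contents:** 1. Introduction, 2. The Score, 3. Cells, 4. Quadrilaterals, 5. Defects, 6. Unequal Spheres, 7. Convex Bodies, 8. Riesz Energy, 9. Dimension Eight.

## Section 1. Introduction

Equal balls in three-space cannot be packed more densely than in the face-centered cubic (fcc) packing, which has density $\pi/\sqrt{18}$. Hales [H1] proposed to prove this by giving a score to the star of each center. He showed that a star made only of quasi-regular tetrahedra scores less than $8\,pt$, the common score of the fcc and hexagonal close (hcp) packings. After a revision of the score that leaves those stars unchanged [FH], Hales and Ferguson proved the bound $8\,pt$ for all stars and found the cases of equality [H2]. The density bound has since been verified formally [H3].

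We have two aims. One is to sharpen the inequality for the score. The other is to use the sharper inequality to solve problems that have the packing of equal balls as a limiting case.

A *packing* is a set of points, called vertices, with mutual distances at least $2$. It is *saturated* if no point can be added. Two vertices are *close neighbors* if their distance is at most $2.51$. A *kissing pattern* is the set of twelve vectors from a vertex of the fcc or hcp packing to its nearest neighbors, in any orientation.

For a vertex $v$, let $d(v)$ be the least $t\le1$ such that the vectors from $v$ to its close neighbors can be matched bijectively with a kissing pattern, with errors at most $t$. Put $d(v)=1$ if there is no such $t$. Let $\sigma(v)$ be the score of the star at $v$.

**Theorem 1.** There is a constant $c>0$ such that every vertex of every saturated packing satisfies
$$\sigma(v)\le 8\,pt-c\,d(v).$$

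The first power of $d(v)$ is best possible, as one sees by dilating the fcc packing. A star of quasi-regular tetrahedra has $d(v)>0$, so Theorem 1 contains the main theorems of both [H1] and [H2]. It does not give a new proof of them, since we rely on [H2].

**Theorem 2.** There is $\epsilon>0$ such that every packing of balls in $\mathbb R^3$ with radii in $[1,1+\epsilon]$ has density at most $\pi/\sqrt{18}$.

The planar analogue is classical [Bl]. The bounds for unequal balls in space in [LOV] and [FP] are not known to be sharp.

Write $\delta_T(K)$ for the greatest density of a packing by translates of a convex body $K$, and $\delta_L(K)$ for the greatest density of a lattice packing.

**Theorem 3.** There is $\epsilon>0$ with the following property. If $K\subset\mathbb R^3$ is a convex body and $E\subset K-K\subset(1+\epsilon)E$ for some ellipsoid $E$ centered at the origin, then $\delta_T(K)=\delta_L(K)$.

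In the plane the equality holds for all convex bodies, by theorems of L. Fejes Tóth and Rogers [R]. Bezdek and Kuperberg [BK, §4] ask whether it always holds in space. The cases they list are tiles, cylinders, bodies between the ball and its rhombic dodecahedron, and bodies with the same difference body as one of these. To our knowledge, no open set of bodies has been treated before.

Let $B_r$ be the ball of radius $r$ at the origin, and write $X_r=X\cap B_r$.

**Theorem 4.** There is $s_0$ such that the following holds for $s\ge s_0$. Let $L$ be the fcc lattice with minimal distance $1$. Let $X\subset\mathbb R^3$ have the same density as $L$, so that $|X_r|/\operatorname{vol}B_r\to\sqrt2$. Then
$$\liminf_{r\to\infty}\frac1{|X_r|}\sum_{v\in X_r}\ \sum_{w\in X_r\setminus\{v\}}|v-w|^{-s}\ \ge\sum_{x\in L\setminus\{0\}}|x|^{-s}.$$
If the averages converge to the right-hand side, then for every $t>0$, all but $o(r^3)$ points of $X_r$ have their twelve nearest neighbors within $t$ of a rotated copy of those in $L$.

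For the corresponding problem among lattices, see [Q] and the work of Luo and Wei cited there. Among all configurations, Riesz minimizers are known in dimensions $8$ and $24$ [C] and have been announced in the plane [O]. Flatley and Theil [FT] proved fcc crystallization for energies with a three-body term. Theorem 4 needs no such term.

One would like to remove the closeness hypothesis from Theorem 3, and to do so in every dimension. The general statement is false. It fails near the ball in dimension eight, although the ball itself has an optimal lattice packing there [Vi].

**Theorem 5.** Arbitrarily close to the ball in $\mathbb R^8$ there are smooth, centrally symmetric convex bodies with $\delta_T(K)>\delta_L(K)$.

According to [BK], no convex body with this property was known, and we are aware of no later example.

The constants $c,\epsilon,s_0$ are not explicit, because one step uses compactness. We do not determine the maximal score of the tetrahedral stars of [H1]. Nor do we settle Theorem 3 for all bodies in $\mathbb R^3$, or Theorem 4 for all $s>3$.

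Here is the plan. Near a kissing pattern, space breaks into almost regular tetrahedra and octahedra, which we call cells. Sections 3 and 4 study them and prove Theorem 1. Section 5 shows that a packing wastes at least the excess volume of its cells, plus a fixed amount for each vertex not surrounded by cells. A small perturbation of the problem cannot recover that fixed amount. Theorems 2, 3, and 4 are thereby reduced to estimates on cells. Section 9 is independent of the others. No new computer calculations are used.

Unless we say otherwise, $c$ and $C$ are positive absolute constants that may change from line to line, and the constants in $O(\cdot)$ are absolute.

## Section 2. The Score

We collect the results that we need from [FH] and [H2]. Numbers refer to the arXiv versions. The description of $V$-cells is that of the published version.

Let $\delta\approx0.7209$ be the density, in a regular octahedron of edge $2$, of the unit balls at its vertices. Let $P$ be a convex polytope with a vertex $v$. Write $\operatorname{sol}(P,v)$ for the solid angle at $v$, and $\Omega(P,v)$ for the part of $P$ nearer to $v$ than to its other vertices. Set
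$$\Gamma(P)=-\delta\operatorname{vol}P+\tfrac13\sum_v\operatorname{sol}(P,v),\qquad \operatorname{vor}(P,v)=-4\delta\operatorname{vol}\Omega(P,v)+\tfrac43\operatorname{sol}(P,v).$$
For simplices, $\operatorname{vor}$ means the analytic continuation of this expression from simplices that contain their circumcenters [H1, 8.6.3]. We always have $\sum_v\operatorname{vor}(P,v)=4\Gamma(P)$. The constant $pt$ is the value of $\Gamma$ on the regular tetrahedron of edge $2$. It satisfies $8\,pt=16\pi/3-4\delta\sqrt{32}$.

Fix a saturated packing $\Lambda$.

**2.1.** A *quasi-regular tetrahedron* is spanned by four mutual close neighbors. A *quarter* is a simplex with five edges of length at most $2.51$ and a sixth, its *diagonal*, of length between $2.51$ and $\sqrt8$. The *$Q$-system* is a nonoverlapping family consisting of all quasi-regular tetrahedra and some quarters. If it contains a quarter, it contains all quarters with the same diagonal [FH, §1].

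A *barrier* is a triangle of close neighbors or a face of a simplex of the $Q$-system. A point outside the $Q$-system belongs to the cell $V(v)$ of the nearest vertex $v$ not hidden from it by a barrier.

**2.2.** The score is [FH, §3]
$$\sigma(v)=\sum_{Q\ni v}\sigma(Q,v)-4\delta\operatorname{vol}V(v)+\tfrac43\operatorname{sol}(V(v),v),$$
where $Q$ runs over the $Q$-system. We need the following cases of the definition of $\sigma(Q,v)$.

A quasi-regular tetrahedron of circumradius less than $1.41$ has $\sigma(Q,v)=\Gamma(Q)$. For a quarter, put $\mu(Q,v)=\Gamma(Q)$ if both faces along the diagonal have circumradius at most $\sqrt2$, and $\mu(Q,v)=\operatorname{vor}(Q,v)$ otherwise. If $v$ is off the diagonal, then $\sigma(Q,v)=\mu(Q,v)$. If the diagonal is $(v,v')$ and four quarters surround it, then $\sigma(Q,v)=\frac12(\mu(Q,v)+\mu(Q,v'))$.

**2.3.** Put $F(v)=(8\,pt-\sigma(v))/(4\delta)$. For $r\ge1$,
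$$\sum_{v\in\Lambda_r}F(v)=\operatorname{vol}B_r-\sqrt{32}\,|\Lambda_r|+O(r^2)$$
[FH, proof of 3.14]. The error is uniform in $\Lambda$, because the score redistributes bounded amounts of Voronoi volume over bounded distances.

**2.4.** The triangles of close neighbors at $v$ cut the unit sphere at $v$ into *standard regions* $R$. The score is the sum of contributions $\sigma(R)$ from the cones over them. A triangular region contributes the score of its tetrahedron. A quadrilateral region has $\sigma(R)\le0$ [FH, 3.13].

Suppose that exactly one diagonal between the corners of a quadrilateral region has length at most $\sqrt8$, and that the cone encloses no vertex within $\sqrt8$ of $v$. If that diagonal is shorter than $\sqrt8$, then $\sigma(R)=\mu(Q_1,v)+\mu(Q_2,v)$, where $Q_1,Q_2$ are the two quarters that it forms [FH, end of §3].

**2.5.** The stars form a compact space, whose points are finite clusters of vertices with combinatorial markings. The score is continuous on this space and has maximum $8\,pt$. At a maximum, the close neighbors of the center form a kissing pattern [H2, §1]. By passing to a convergent subsequence, we obtain for each $\eta>0$
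$$\sup\{\sigma(v):d(v)\ge\eta\}<8\,pt,\tag{2.6}$$
where the supremum is over all saturated packings.

## Section 3. Cells

An *$\eta$-cell* is the convex hull of four or six vertices of a packing that lie within $\eta$ of the respective vertices of a regular tetrahedron or octahedron of edge $2$. Fix a small absolute constant $\eta_0$, and call the $\eta_0$-cells simply *cells*. From now on $\eta$ is sufficiently small compared with $\eta_0$.

Let $\operatorname{vol}_0P$ and $\operatorname{sol}_0P$ be the volume and solid angle of the regular model of a cell $P$. Thus $\operatorname{vol}_0P$ is $\sqrt{32}/6$ or $2\sqrt{32}/3$. The *excess* of $P$ is $\operatorname{exc}P=\operatorname{vol}P-\operatorname{vol}_0P$.

**Lemma 3.1.** Near either regular solid, the edge lengths are smooth coordinates for the shape, and the volume has positive partial derivatives. The excess of a cell lies between two positive multiples of $\sum_e(|e|-2)$, and $P$ is an $O(\operatorname{exc}P)$-cell. A tetrahedral cell satisfies $\Gamma(P)\le pt-c\operatorname{exc}P$.

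**Proof:** Both solids are infinitesimally rigid, by the Cauchy–Dehn theorem, so the inverse function theorem gives the coordinates. At the regular solid, the partial derivatives of the volume are equal by symmetry. They are positive, since dilation increases volume. The total solid angle is invariant under dilation, so its partial derivatives vanish there. The assertions follow. ∎

We use the following properties of the two kissing patterns. Each spans a polyhedron with eight equilateral triangles and six squares, two of each at every vertex. Distances within a pattern are $2$, $\sqrt8$, or at least $\sqrt{32/3}$. The pairs at distance $2$ are the edges, and the triangles of side $2$ are faces. The pairs at distance $\sqrt8$ are the diagonals of the squares. The distance $\sqrt{32/3}$ occurs in the hcp pattern.

**Lemma 3.2.** Suppose that $d(w)\le\eta$ for every vertex $w$ within $3$ of $v$. Then $v$ is a vertex of exactly fourteen cells, one for each face of its pattern. They are $O(\eta)$-cells, and their cones at $v$ tile space. Every triangle of close neighbors at $v$ is a face of one of them, and every quasi-regular tetrahedron at $v$ is one of them. Every quarter with $v$ as a vertex off its diagonal is spanned by vertices of one of the six octahedra.

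**Proof:** Each triangle of the pattern gives a tetrahedron. Let $v_1,\dots,v_4$, in cyclic order, be the neighbors belonging to a square. In the pattern at $v_1$, the vertices $v_2$ and $v_4$ must be opposite corners of a square. Its other two corners have distance $2+O(\eta)$ from $v_1,v_2,v_4$.

The spheres of radius $2$ about these three points meet transversally in two points. One is near $v$, and the other is near the mirror image of $v$ in the plane of $v_1,v_2,v_4$. Hence there is a vertex within $O(\eta)$ of the mirror image. It is unique, and it completes an octahedron. The other assertions follow from the listed properties of the patterns. ∎

**Lemma 3.3.** There are numbers $f(P,w)$, indexed by cells $P$ of $\Lambda$ and their vertices $w$, with the following property. If $d\le\eta$ at every vertex within $20$ of $v$, then $F(v)=\sum_{P\ni v}f(P,v)$, and each cell $P$ at $v$ satisfies
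$$\sum_{w}f(P,w)=\operatorname{exc}P,\qquad f(P,w)=O(\operatorname{exc}P).$$

**Proof:** We first show that a vertex nearest to a point $x$ of a cell $P$ is a vertex of $P$. Let $w$ be any other vertex. Every point of $P$ is less than $2$ from a vertex of $P$, so $w\notin P$. The segment from $x$ to $w$ therefore meets a face in a convex combination $z=\sum\lambda_iv_i$ of its vertices. The sum $\sum\lambda_i|z-v_i|^2$ is at most the squared circumradius of the face, which is less than $2$. Hence
$$|w-z|^2=\sum\lambda_i|w-v_i|^2-\sum\lambda_i|z-v_i|^2>2>\min_i|z-v_i|^2,$$
and some $v_i$ is nearer to $x$ than $w$ is.

It follows that distinct cells near $v$ do not overlap. Indeed, a vertex nearest to a common interior point would belong to both, contrary to Lemma 3.2.

By Lemma 3.2 and 2.1, each octahedron $P$ at $v$ is now of one of two kinds. Either it is divided into four quarters of the $Q$-system, or its interior meets no simplex of the $Q$-system and no barrier. The faces of cells are barriers. So $V(v)$ is, up to a null set, the union of the sets $\Omega(P,v)$ over the undivided octahedra at $v$.

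Define $\sigma(P,w)$ as $\Gamma(P)$ for a tetrahedron and as $\operatorname{vor}(P,w)$ for an undivided octahedron. For a divided octahedron, define it as the sum of $\sigma(Q,w)$ over its quarters at $w$. By 2.2,
$$\sigma(v)=\sum_{P\ni v}\sigma(P,v),\qquad\sum_w\sigma(P,w)=4\Gamma(P).$$

Put $\sigma_0P=pt$ for tetrahedra and $\sigma_0P=0$ for octahedra. In a regular octahedron each $\Omega(P,w)$ has density $\delta$, and for a quarter $Q$ the set $\Omega(Q,w)$ is one of two or four congruent pieces of $\Omega(P,w)$. So $\operatorname{vor}(P,w)$, $\operatorname{vor}(Q,w)$, and $\Gamma(Q)$ all vanish there. They are Lipschitz functions of the vertices. Lemma 3.1 gives $\sigma(P,w)=\sigma_0P+O(\operatorname{exc}P)$ for every kind of cell. Set
$$f(P,w)=\frac{\sigma_0P-\sigma(P,w)}{4\delta}+\frac{\operatorname{sol}(P,w)-\operatorname{sol}_0P}{3\delta}.$$
The bound on $f$ follows. The sum over $w$ is $\operatorname{exc}P$ by the definition of $\Gamma$. The sum over $P\ni v$ is $F(v)$, because the actual solid angles and the regular ones both add up to $4\pi$. ∎

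## Section 4. Quadrilaterals

We prove Theorem 1. By (2.6), we may assume that $d(v)\le\eta$ for a small fixed $\eta$. Take $v=0$.

There are eight triangular and six quadrilateral regions. Let $g$ be the sum of $|e|-2$ over the $36$ edges of the eight tetrahedra. By Lemma 3.1, the tetrahedra contribute at most $8\,pt-cg$. This alone is not enough, because the $36$ edges can flex to first order. The quadrilaterals must pay for that flex.

Let $R$ be a quadrilateral region with corners $v_1,\dots,v_4$. Label them so that $p=|v_1-v_3|\le q=|v_2-v_4|$, and put $t=t(R)=\max(0,\sqrt8-p)$.

The five points $0,v_1,\dots,v_4$ form two simplices glued along $(0,v_1,v_3)$. Their shape depends smoothly on $p$ and the eight short edges. When the short edges equal $2$, we have $(16-p^2)(16-q^2)=64$. Hence in general
$$q-\sqrt8=\sqrt8-p+O\big(g+(\sqrt8-p)^2\big).\tag{4.1}$$
If $p>\sqrt8$, this forces $p-\sqrt8=O(g)$. In every case the five points are therefore within $O(g+t)$ of half a regular octahedron. Joining the fourteen pieces along their common faces gives
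$$d(v)=O\Big(g+\sum_Rt(R)\Big).\tag{4.2}$$

**Lemma 4.3.** $\sigma(R)\le-ct+Cg$.

**Proof:** Fix a large constant $M$. If $t\le Mg$, the claim follows from $\sigma(R)\le0$. Assume that $t>Mg$. Then $q>\sqrt8$ by (4.1).

A triangle with sides $2,2,p$ has circumradius $4/\sqrt{16-p^2}$. So a triangle whose sides are within $O(g)$ of these has circumradius
$$\sqrt2-t/2+O(g+t^2)<\sqrt2.\tag{4.4}$$

Suppose that the cone over $R$ encloses a vertex $w$ with $|w|\le\sqrt8$. Put $u=w/|w|$ and $x_i=2v_i/|v_i|$. From $|w-v_i|\ge2$ we get $u\cdot x_i\le\sqrt2+O(g)$ for all $i$. We may assume that the ray through $u$ meets the triangle $x_1x_2x_3$. By (4.4), the plane of that triangle has distance $\sqrt2+t/2+O(g+t^2)$ from the origin. Some $u\cdot x_i$ is at least this large. This is a contradiction for large $M$ and small $\eta$.

By 2.4 and (4.4), $\sigma(R)=\Gamma(Q_1)+\Gamma(Q_2)=2\gamma(p)+O(g)$. Here $\gamma(p)$ is the value of $\Gamma$ on the simplex with edges $p,2,2,2,2,2$. Its volume is $p\sqrt{12-p^2}/6$, and its dihedral angles are
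$$2\arcsin\frac p{\sqrt{12}},\qquad2\arcsin\frac2{\sqrt{16-p^2}},\qquad\arccos\frac p{\sqrt{48-3p^2}}\quad\text{(four times)}.$$
At $p=\sqrt8$ the volume has derivative $-1/3$, and the angles have derivatives $1$, $1/\sqrt2$, and $-1/2$. The total solid angle is twice the sum of the dihedral angles, minus $4\pi$. Thus
$$\gamma(\sqrt8)=0,\qquad\gamma'(\sqrt8)=(\delta+\sqrt2-2)/3>0.04,$$
and the lemma follows. ∎

**Proof of Theorem 1:** Since $\sigma(R)\le0$, we have $\sigma(R)\le\theta(-ct(R)+Cg)$ for every $\theta\in[0,1]$. Choose $\theta$ so small that the tetrahedra absorb the terms $\theta Cg$. Then apply (4.2). ∎

## Section 5. Defects

The next proposition is the only form in which Theorem 1 will be used. It is essential that the excess has coefficient exactly $1$.

**Proposition 5.1.** For each sufficiently small $\eta>0$ there is $c_\eta>0$ with the following property. Let $r\ge1$, and let $X\subset B_r$ be a packing. Then there is a family $\mathcal C$ of nonoverlapping $\eta$-cells with vertices in $X$ such that
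$$\operatorname{vol}B_r-\sqrt{32}\,|X|\ \ge\ \sum_{P\in\mathcal C}\operatorname{exc}P+c_\eta b-O(r^2).\tag{5.2}$$
Here $b$ is the number of *defects*, that is, of points of $X$ lying in fewer than fourteen cells of $\mathcal C$. All vertices of cells of $\mathcal C$ satisfy the hypothesis of Lemma 3.2 in a saturated packing containing $X$.

**Proof:** Extend $X$ to a saturated packing $\Lambda$. Choose $\eta'\le\eta$ so small that Lemma 3.2, applied with $\eta'$, produces $\eta$-cells. For $v\in\Lambda_r$, put $d^*(v)=d(v)$ if $|v|\le r-20$, and $d^*(v)=1$ otherwise. By Theorem 1, $F\ge0$ everywhere, and $F\ge c_0d^*$ except at $O(r^2)$ vertices.

Let $Z=\{v\in\Lambda_r:d^*(v)>\eta'\}$. Let $Z_k$ be the set of points of $\Lambda_r$ within $20k$ of $Z$, and put $S_k=\sum_{Z_k}d^*$.

Fix $k\ge1$ and put $G=\Lambda_r\setminus Z_k$. Lemma 3.3 applies at each vertex of $G$. We sum it over $G$. A cell with all its vertices in $G$ contributes its excess. Any other cell $P$ meeting $G$ has all its vertices in $Z_{k+1}\setminus Z_{k-1}$, and it contributes $O(\operatorname{exc}P)=O(\sum_{w\in P}d^*(w))$. Therefore
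$$\sum_{\Lambda_r}F\ge\sum_{P\text{ in }G}\operatorname{exc}P+c_0S_k-C_0(S_{k+1}-S_{k-1})-O(r^2).\tag{5.3}$$

We choose $k$ by the usual ball-growing argument. Put $\beta=1+c_0/(2C_0)$, and fix $J$ with $\eta'\beta^J>(40J+1)^3$. A ball of radius $\rho$ holds at most $(\rho+1)^3$ vertices, so
$$S_0\ge\eta'|Z|,\qquad S_{2J}\le|Z_{2J}|\le(40J+1)^3|Z|.$$
Hence $S_{2j+2}\le\beta S_{2j}$ for some $j<J$. Take $k=2j+1$. The two middle terms of (5.3) then add up to at least $c_0\eta'|Z|/2$. This is at least $c'|Z_k|$, with $c'>0$ depending only on $\eta$.

Let $\mathcal C$ consist of the cells with all vertices in $G\cap X$. Excesses are nonnegative, so 2.3 gives
$$\operatorname{vol}B_r-\sqrt{32}\,|X|\ge\sum_{\mathcal C}\operatorname{exc}P+c'|Z_k|+\sqrt{32}\,|\Lambda_r\setminus X|-O(r^2).$$
Every defect is within $3$ of $Z_k\cup(\Lambda_r\setminus X)$. Thus $b\le64(|Z_k|+|\Lambda_r\setminus X|)$, and (5.2) follows. ∎

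At a point that is not a defect, the solid angles of the cells add up to $4\pi$. If each cell shares $\operatorname{vol}_0P$ equally among its vertices, such a point receives $\sqrt{32}$.

## Section 6. Unequal Spheres

To compare a cell with the balls at its vertices, we add a correction term that cancels around each vertex. The useful fact is that the solid angles depend on the radii, to first order, through a graph Laplacian. For tetrahedra this goes back to Cooper and Rivin [CR].

**Lemma 6.1.** There is a constant $M$ such that the following holds for small $\eta$ and $\epsilon$. Let $P$ be an $\eta$-cell with $n$ vertices, which carry nonoverlapping balls of radii $r_v\in[1,1+\epsilon]$. Then
$$\operatorname{exc}P\ge\sum_v\Big(\frac{\operatorname{vol}_0P}{n}(r_v^3-1)+M(r_v-1)\big(\operatorname{sol}(P,v)-\operatorname{sol}_0P\big)\Big).$$

**Proof:** Shorten each edge $(v,w)$ to the length $r_v+r_w$, and let $g$ be the total shortening. By Lemma 3.1, the left side drops by at least $cg$. The right side changes by $O(M\epsilon g)$. If $M\epsilon$ is small, it therefore suffices to treat the case in which every edge has length $r_v+r_w$.

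Let $\bar r$ be the mean radius, and put $q=\sum(r_v-\bar r)^2$. By symmetry and homogeneity, $\operatorname{vol}P=\bar r^3\operatorname{vol}_0P+O(q)$. Also $\frac1n\sum r_v^3=\bar r^3+O(q)$. Thus
$$\operatorname{exc}P\ge\frac{\operatorname{vol}_0P}n\sum_v(r_v^3-1)-Cq.\tag{6.2}$$

Start from equal radii and increase $r_v$ alone. Then $v$ moves away from the fixed triangle or square of its neighbors, so its solid angle has negative derivative. In an octahedron, the solid angle at the opposite vertex does not change. Symmetry and invariance under dilation now give
$$\operatorname{sol}(P,v)-\operatorname{sol}_0P=\frac\alpha{\bar r}\sum_{w\sim v}(r_w-r_v)+O(q),$$
where $\alpha>0$ depends only on $n$. Hence
$$\sum_v(r_v-1)\big(\operatorname{sol}(P,v)-\operatorname{sol}_0P\big)=-\frac\alpha{\bar r}\sum_{\text{edges}}(r_v-r_w)^2+O(\epsilon q)\le-cq.$$
With (6.2), this proves the lemma for large $M$. ∎

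**Proof of Theorem 2:** Fix $\eta$, and apply Proposition 5.1 to the set $X$ of centers in $B_r$. Sum Lemma 6.1 over $\mathcal C$. A point that is not a defect contributes exactly $\sqrt{32}(r_v^3-1)$. At a defect, both this quantity and the actual contribution are $O(\epsilon)$. So
$$\operatorname{vol}B_r\ge\sqrt{32}\sum_Xr_v^3+(c_\eta-O(\epsilon))\,b-O(r^2).$$
For small $\epsilon$, the density is at most $(4\pi/3)/\sqrt{32}=\pi/\sqrt{18}$. ∎

## Section 7. Convex Bodies

The bodies $K$ and $\frac12(K-K)$ are packed by the same sets of translations. After a linear map, we may therefore assume that $K=-K$ and $B_1\subset K\subset B_{1+\epsilon}$. Let $\|\cdot\|$ be the norm with unit ball $K$.

Call a lattice *admissible* if its nonzero vectors have norm at least $2$. Let $D$ be the least covolume of an admissible lattice. Then $\sqrt{32}\le D\le(1+\epsilon)^3\sqrt{32}$. For a lattice near the fcc lattice of minimal distance $2$, admissibility needs to be checked only on its twelve short vectors.

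Put $\lambda=\eta+\sqrt\epsilon$. A subgradient $n$ of $\|\cdot\|$ at $x\ne0$ satisfies $|n|\le1$ and $n\cdot x\ge|x|/(1+\epsilon)$. Hence $|n-x/|x||^2\le2\epsilon$. It follows that if $\hat e$ is a unit vector, $e=2\hat e+O(\eta)$, and $z=O(\eta)$, then
$$\|e+z\|=\|e\|+\hat e\cdot z+O(\lambda|z|).\tag{7.1}$$
No smoothness of $K$ is needed.

**Lemma 7.2.** If $\lambda$ is small and every edge of an $\eta$-cell $P$ has norm at least $2$, then $\operatorname{vol}P\ge(D/\sqrt{32})\operatorname{vol}_0P$.

**Proof:** The edges of a tetrahedral cell generate an admissible lattice of covolume $6\operatorname{vol}P$. This settles that case.

Write the vertices of an octahedral cell as $m_i\pm a_i$, for $i=1,2,3$. Here $a_i=\sqrt2u_i+O(\eta)$ for an orthonormal basis $(u_i)$, and $m_{ij}=m_i-m_j=O(\eta)$. Adding the signed volumes of the cones over the eight faces gives $\operatorname{vol}P=\frac43|\det(a_1,a_2,a_3)|$. So the six vectors $e=a_i\pm a_j$, $i<j$, generate a lattice $L'$ of covolume $\frac32\operatorname{vol}P$. This lattice need not be admissible. We correct it without increasing its covolume.

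Put $\hat e=(u_i\pm u_j)/\sqrt2$, $t_e=|\hat e\cdot m_{ij}|$, and $H=\sum_et_e$. Both $u_i\cdot m_{ij}$ and $u_j\cdot m_{ij}$ are $O(H)$. The relation $m_{12}+m_{23}+m_{31}=0$ then bounds the third component, so $m_{ij}=O(H)$. Both $e+m_{ij}$ and $e-m_{ij}$ are edge vectors of $P$. By (7.1),
$$\|e\|\ge2+t_e-O(\lambda H).$$

The six matrices $\hat e\hat e^T$ form a basis of the symmetric matrices, and their sum is $2I$. Let $S$ be the symmetric matrix with $\hat e\cdot S\hat e=H/24-t_e/2$ for all $e$. Then $S=O(H)$ and $\operatorname{tr}S=-H/8$. By (7.1) again,
$$\|e+Se\|\ge2+H/12-O(\lambda H)\ge2,\qquad\det(I+S)=1-H/8+O(H^2)\le1.$$
Thus $(I+S)L'$ is admissible, and $D\le\frac32\operatorname{vol}P$. ∎

**Proof of Theorem 3:** Fix a small $\eta$. Let $X$ be the set of centers in $B_r$ of a packing by translates of $K$. Since $\sum_{\mathcal C}\operatorname{vol}_0P\ge\sqrt{32}(|X|-b)$, Proposition 5.1 and Lemma 7.2 give
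$$\operatorname{vol}B_r\ge D|X|+\big(c_\eta-(D-\sqrt{32})\big)b-O(r^2).$$
The coefficient of $b$ is positive for small $\epsilon$. The density is therefore at most $\operatorname{vol}K/D=\delta_L(K)$. ∎

## Section 8. Riesz Energy

We express the interactions at long range in terms of the strains of the edges. This idea is due to Theil [T], and it is used in space in [FT]. Proposition 5.1 supplies the control of defects.

In this section $o(1)$ refers to $s\to\infty$. Let $L$ be as in Theorem 4, and set
$$\zeta=\sum_{x\in L\setminus\{0\}}|x|^{-s},\qquad a=2\Big(\frac{(s+3)\zeta}3\Big)^{1/s},\qquad\kappa=\frac{3\sqrt2\,a^3}{s\zeta},\qquad\nu=\frac{a^3}{\sqrt2}+\frac{\kappa\zeta}2.$$
Then $\zeta\to12$, $a\to2$ from above, and $s\kappa\to2\sqrt2$. The potential $W(y)=\kappa(a/y)^s$ satisfies $W(2)=2\nu$. Let $W(X)$ be the sum of $W(|v-w|)$ over the unordered pairs of a finite set $X$. We shall prove that every finite $X\subset B_r$ satisfies
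$$W(X)+\operatorname{vol}B_r\ge\nu|X|-O(r^2).\tag{8.1}$$

If two points are less than $2$ apart, deleting one of them lowers $W(X)-\nu|X|$ by at least $\nu$. So we may assume that $X$ is a packing.

Apply Proposition 5.1, with $s$ so large that $a<2+\eta$. Each point that is not a defect is of fcc type or hcp type, according to its pattern. Let $h$ be the number of points of hcp type, and let $N=|X|$.

By an edge we mean an edge of a cell of $\mathcal C$. Its *strain* is $\xi_e=|e|/a-1\in[-\eta,\eta]$. Its weight $\theta_e$ counts $1/6$ for each tetrahedron and $1/3$ for each octahedron of $\mathcal C$ along it. Then $1/6\le\theta_e\le1$. An edge at a point that is not a defect lies in two cells of each kind, so it has weight $1$. Put
$$\Xi_1=\sum_e\theta_e\xi_e,\qquad\Xi_2=\sum_e\xi_e^2,\qquad A=N-s\,\Xi_1/6,\qquad Y=\Xi_2+b+h.$$

**Lemma 8.2.** For large $s$, the pairs at distance more than $3.4$ have total energy at least
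$$\frac{\kappa A}2\sum_{x\in L,\ |x|\ge\sqrt3}|x|^{-s}-O(3^{-s/2}Y).$$

**Proof:** Let $\ell\ge\sqrt3$ be a length occurring in $L$, and let $n$ be the number of vectors of that length. Let $L(j)$ be the set of points reached from $0$ in at most $j$ steps along minimal vectors. Put $m=\lceil2\ell\rceil+2\le4\ell$. The $n$ vectors lie in $L(m-2)$.

For $v\in X$, let $\tau(v)^2$ be the number of defects and points of hcp type within $30\ell$ of $v$, plus the sum of $\xi_e^2$ over the edges with an endpoint within $30\ell$ of $v$. Call $v$ *$\ell$-good* if $\tau(v)\le c_1\ell^{-2}$, where $c_1$ is a small absolute constant. Since $\sum_v\tau(v)^2=O(\ell^3Y)$, only $O(\ell^7Y)$ points fail to be $\ell$-good.

*Charts.* Let $L_{\min}$ be the set of minimal vectors. At each point $w$ of fcc type, fix an orthogonal map $R_w$ for which $w+aR_wL_{\min}$ best matches the twelve neighbors.

Let $v$ be $\ell$-good, and write $\tau=\tau(v)$. All points within $20\ell$ of $v$ are of fcc type. By Lemma 3.1, the matching error at each is $O(\tau)$. Adjacent points $w,w'$ share a tetrahedron, and its twelve oriented edges approximate both $aR_wL_{\min}$ and $aR_{w'}L_{\min}$. So the set $R_wL_{\min}$ drifts by $O(j\tau)$ along a path of $j$ edges from $v$.

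By following paths, we find for each $x\in L(2m)$ a point of $X$ of the form
$$\phi_v(x)=v+aR_v(x+u(x)),\qquad|u(x)|=O(\tau\ell^2)<0.01.$$
It is unique, because $X$ is a packing. Thus $\phi_v$ is injective and does not depend on $\ell$. It carries the twelve neighbors of each $x\in L(2m-1)$ onto those of $\phi_v(x)$.

*Linearization.* For a map $u$ from $L$ to $\mathbb R^3$ and an edge $e=(p,q)$ of $L$, put $\xi_e(u)=(p-q)\cdot(u(p)-u(q))$. By infinitesimal rigidity, on each tetrahedron or octahedron of $L$ the map $u$ is within $O(\max|\xi_e(u)|)$ of an infinitesimal rigid motion.

If $|x|=\ell$, join $0$ to $x$ by a chain of $O(\ell)$ such solids in $L(m)$, with consecutive ones sharing a face. Comparing the motions along the chain gives $x\cdot(u(x)-u(0))=O(\ell^3\max|\xi_e(u)|)$, where $e$ runs over the edges in $L(m)$. By duality, there are coefficients $c_e$, supported on those edges, such that for all $u$
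$$\frac1{n\ell^2}\sum_{|x|=\ell}x\cdot(u(x)-u(0))=\sum_ec_e\,\xi_e(u),\qquad\sum_e|c_e|=O(\ell).$$
By averaging, we make them invariant under the point group of $L$. Taking $u(x)=x$ gives $\sum c_e=1$. So the coefficients in each of the six edge directions add up to $1/6$.

Apply this to the displacement $u$ of a chart. We have $\xi_{\phi_v(e)}=\xi_e(u)+O(\tau^2\ell^4)$ and
$$\frac{|\phi_v(x)-v|}{a\ell}=1+\frac{x\cdot u(x)}{\ell^2}+O(\tau^2\ell^2).$$
Since $W$ lies above its tangent at $a\ell$,
$$\sum_{|x|=\ell}W(|\phi_v(x)-v|)\ge n\kappa\ell^{-s}\Big(1-s\sum_ec_e\,\xi_{\phi_v(e)}-O(s\ell^5\tau(v)^2)\Big).\tag{8.3}$$

*Summation.* Sum (8.3) over the $\ell$-good points. Consider an edge $e'$ of $X$ with an endpoint $w$ such that all points within $30\ell$ of $w$ are $\ell$-good. Write $e'=\phi_w(e_0)$.

A point $v$ whose sum involves $e'$ is joined to $w$ by at most $m$ edges, so $v=\phi_w(z)$ with $z\in L(m)$. For every such $z$, the drift estimate gives $R_v=R_wg+O(\ell\tau(w))$, with $g$ in the point group. By uniqueness, $\phi_v(x)=\phi_w(z+gx)$ on $L(m)$. So $v$ contributes the coefficient $c_{e_0-z}$ to $\xi_{e'}$. The total coefficient is
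$$\sum_zc_{e_0-z}=\tfrac16=\theta_{e'}/6.$$

There are $O(\ell^{10}Y)$ other edges, each with total coefficient $O(\ell^4)$. The sum of (8.3) is therefore at least
$$n\kappa\ell^{-s}\big(A-O(s\ell^{14}Y)\big).$$
The ordered pairs $(v,\phi_v(x))$ used for the various lengths $\ell$ are all distinct, and their distances exceed $3.4$. Sum over $\ell$ and divide by two. The error is as stated, because $s\kappa=O(1)$ and $\sum_{|x|\ge\sqrt3}|x|^{14-s}=O(3^{-s/2})$ for $s\ge18$. ∎

**Proof of Theorem 4:** We estimate the excess and three further classes of pairs.

Expand the volume of each cell about the regular solid of edge $a$. By symmetry and homogeneity, the strain $\xi_e$ receives the total coefficient $\theta_ea^3/(2\sqrt2)=\theta_es\kappa\zeta/12$. Thus
$$\sum_{\mathcal C}\operatorname{exc}P=\Big(\frac{a^3}{\sqrt2}-\sqrt{32}\Big)N+\frac{s\kappa\zeta}{12}\,\Xi_1+O(\Xi_2)+o(1)\,b.\tag{8.4}$$

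Next consider the edges. The function $((1+\xi)^{-s}-1+s\xi)/\xi^2$ is decreasing, so it is at least $(s\eta-1)/\eta^2$ for $\xi\le\eta$. For large $s$ this gives $W(|e|)\ge\kappa(1-s\xi_e)+\xi_e^2/\eta$. The energy of the edges is therefore at least
$$\sum_e\theta_eW(|e|)\ge6\kappa(A-b)+\Xi_2/(6\eta).\tag{8.5}$$

By symmetry and homogeneity again, the three diagonals of an octahedron have mean length $\sqrt2a\big(1+\frac1{12}\sum\xi_e+O(\sum\xi_e^2)\big)$, where the sums run over its edges. There are $N+O(b)$ octahedra, and their diagonals are distinct. By convexity of $W$, the diagonals have energy at least
$$3\kappa\,2^{-s/2}A-O\big(2^{-s/2}(\Xi_2+b)\big).\tag{8.6}$$

Finally, each point of hcp type has two neighbors at distance $\sqrt{32/3}+O(\eta)$, which lies between $3.2$ and $3.3$. A given pair arises from at most twelve points. These pairs have energy at least
$$\kappa\,(1.65)^{-s}h/12.\tag{8.7}$$

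The pairs counted in (8.5), (8.6), (8.7), and Lemma 8.2 have lengths in disjoint ranges. Their main terms add up to $\kappa\zeta A/2$, and the multiple of $\Xi_1$ in this sum cancels the one in (8.4). By (5.2),
$$W(X)+\operatorname{vol}B_r-\nu N\ge\Big(\frac1{6\eta}-O(1)\Big)\Xi_2+(c_\eta-o(1))\,b+\Big(\frac{\kappa(1.65)^{-s}}{12}-O(3^{-s/2})\Big)h-O(r^2).$$
Choose $\eta$ small, and then $s$ large. Since $1.65<\sqrt3$ and $\kappa\sim2\sqrt2/s$, all three coefficients are positive. This proves (8.1).

Dilate the set of Theorem 4 by the factor $a$. Then $\operatorname{vol}B_r/|X_r|\to a^3/\sqrt2$, and (8.1) gives $\liminf W(X_r)/|X_r|\ge\kappa\zeta/2$. This is the required inequality.

If the averages converge to this bound, then $\Xi_2$, $b$, $h$, and the number of deleted points are all $o(r^3)$. The last assertion of the theorem follows from Lemma 3.1. ∎

## Section 9. Dimension Eight

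We deform the ball so that $E_8$ remains the best lattice, while only some of its roots remain contacts. Kallus [K] exploited the same redundancy among the roots in studying lattice densities near the ball. We choose the contacts so that three cosets of a sublattice can slide, much as in the fluid packings of [CS].

Work in the hyperplane $\sum x_i=0$ of $\mathbb R^9$. Put $w_{ijk}=e_i+e_j+e_k-\frac13(1,\dots,1)$ and $w=w_{123}$. Then
$$E_8=A_8\cup(A_8+w)\cup(A_8+2w).$$
This lattice has covolume $1$. Its set $\Phi$ of $240$ roots consists of the vectors $e_i-e_j$ and $\pm w_{ijk}$, all of length $\sqrt2$. Let $S=S_0\cup S_1$, where
$$S_0=\{e_i-e_j:\{i,j\}\ne\{1,2\}\},\qquad S_1=\{\pm w_{1jk}:3\le j<k\}.$$
The next lemma is Voronoi's argument for perfect eutactic forms, applied to $S$.

**Lemma 9.1.** Let $T$ be a sufficiently small symmetric map with $\operatorname{tr}T\le0$, and let $\rho\ge0$. If $\log(|e^Tx|/|x|)\ge-\rho$ for all $x\in S$, then $T=O(\rho)$.

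**Proof:** The $36$ maps $M_{ij}=(e_i-e_j)(e_i-e_j)^T$, $i<j$, form a basis of the symmetric maps of the hyperplane. We have
$$I=\tfrac19\sum M_{ij},\qquad xx^T=-\sum x_ix_jM_{ij}.$$
For $x\in S_1$ we have $x_ix_j\ge-2/9$. The pair $(1,2)$ is the only one for which equality holds throughout $S_1$.

It follows that the maps $xx^T$, $x\in S$, span the symmetric maps. Moreover, $I$ minus half the mean of $xx^T$ over $S_1$ is a strictly positive combination of the $M_{ij}$ other than $M_{12}$. So $I=\sum_S\lambda_xxx^T$ with every $\lambda_x>0$.

By hypothesis, $x\cdot Tx\ge-O(\rho+|T|^2)$ on $S$, and $\sum_S\lambda_x\,x\cdot Tx=\operatorname{tr}T\le0$. So each $x\cdot Tx$ is $O(\rho+|T|^2)$, and the same bound holds for $T$. Since $T$ is small, $T=O(\rho)$. ∎

Choose smooth even functions $g\ge0$ and $0\le\chi\le1$ on the nonzero vectors, homogeneous of degree zero. Let $g$ vanish exactly in the root directions. Let $\chi$ vanish near $S$ and be positive on $\Phi\setminus S$.

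The sum $\sum_\Phi g(Rx)$ vanishes for an orthogonal map $R$ only when $R$ is an automorphism of $E_8$. By compactness, we can fix $\tau>0$ with the following property. If $\sum_\Phi g(Rx)\le240\tau$, then for some automorphism $\gamma$ the set $R\gamma S$ lies in the interior of $\{\chi=0\}$.

Put $f=g-\tau\chi$ and
$$\|x\|=|x|\,(1-\epsilon f(x)),\qquad K=\{x:\|x\|\le1/\sqrt2\}.$$
For small $\epsilon>0$ this is a norm. The body $K$ is smooth and strictly convex, and it tends to a ball as $\epsilon\to0$. Two translates of $K$ do not overlap exactly when their difference has norm at least $\sqrt2$.

**Lemma 9.2.** For small $\epsilon$, every packing lattice of $K$ has covolume at least $1$.

**Proof:** Suppose that there are packing lattices of covolume less than $1$ along a sequence $\epsilon\to0$. The lattice $E_8$ is the unique densest lattice for the ball [Ve]. By Mahler's compactness theorem, along a subsequence our lattices have the form $AE_8$, with $A$ tending to an orthogonal map $R$.

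Write $A=R'e^T$, with $R'$ orthogonal and $T$ symmetric. Then $T\to0$ and $\operatorname{tr}T<0$. The packing condition gives
$$\log(|Ax|/|x|)\ge\epsilon f(Ax),\qquad x\in\Phi.\tag{9.3}$$
By Lemma 9.1, $T=O(\epsilon)$. Since $\sum_\Phi xx^T=60I$, the left sides of (9.3) add up to $30\operatorname{tr}T+O(\epsilon^2)$.

Divide by $\epsilon$ and pass to the limit. We get $\sum_\Phi f(Rx)\le0$, and so $\sum_\Phi g(Rx)\le240\tau$. Replace $A$ by $A\gamma$, which does not change the lattice. Then $f(Ax)\ge0$ for $x\in S$, once $\epsilon$ is small. By (9.3) and Lemma 9.1 with $\rho=0$, we have $T=0$. This contradicts $\operatorname{tr}T<0$. ∎

**Proof of Theorem 5:** Fix such an $\epsilon$. The vectors of $S$ have norm $\sqrt2$, and all other nonzero vectors of $E_8$ have larger norm. At $x\in S$ the function $f$ has a local minimum equal to zero, so the gradient of the norm there is $x/|x|$.

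Every vector of $S_1$ satisfies $x_1+2x_2=0$. So the hyperplane $\sum x_i=0$ contains a vector $u\ne0$ orthogonal to all of $S_1$. By strict convexity, $\|x+tu\|>\sqrt2$ for $x\in S_1$ and $t\ne0$.

For small $t>0$, consider the periodic set
$$X=A_8\cup(A_8+w+tu)\cup(A_8+2w+2tu).$$
It has one point per unit volume. Its nonzero differences have the form $y+ktu$, with $y\in E_8\setminus\{0\}$ and $|k|\le2$. Here $k=0$ exactly when $y\in A_8$. Thus every nonzero difference has norm greater than $\sqrt2$, except for the vectors of $S_0$.

Let $T$ be the symmetric map of the hyperplane with $x\cdot Tx=x_1x_2+|x|^2/100$. This form is positive on $S_0$, and
$$\operatorname{tr}T=-\tfrac19+\tfrac8{100}<0.$$
For small $\theta>0$, the map $I+\theta T$ therefore increases the norms of the vectors of $S_0$ and has determinant less than $1$. The other inequalities remain strict, since only finitely many differences are short.

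Hence $(I+\theta T)X$ gives a packing of $K$ with more than one point per unit volume. By Lemma 9.2, $\delta_T(K)>\operatorname{vol}K=\delta_L(K)$. ∎
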